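\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Round-by-Round Moment Matching,\\ with Applications to Learning Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds of interaction are needed to learn a halfspace under local differential privacy. Dagan and Feldman [STOC 2020] showed that one round requires exponentially many users, and asked whether a small number of rounds is enough. Using a \emph{global decay bound} on the polynomial coefficients of an arbitrary query, we prove a moment matching theorem for protocols with many rounds. It has three applications:
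\begin{enumerate}
\item With $\mathrm{poly}(d)$ users, learning halfspaces over $\{\pm1\}^d$ to error $0.49$ takes $d^{\Omega(1)}$ rounds, whatever the form of the hypothesis.
\item Learning halfspaces of margin $\gamma$ to error $\gamma$ in $r=O(1)$ rounds takes $\exp(\gamma^{-\Omega(1/r)})$ users. With $\mathrm{poly}(1/\gamma)$ users it takes $\Omega(\log(1/\gamma))$ rounds. For one round and constant error, the optimal exponent of $1/\gamma$ is $1/2$, where earlier lower bounds approached $2/5$.
\item If the hypothesis must be a halfspace, the same task takes $\gamma^{-\Omega(1)}$ rounds with $\mathrm{poly}(1/\gamma)$ users.
\end{enumerate}
We also give a protocol that learns large-margin halfspaces in polylogarithmically many rounds with quasi-polynomially many users. For every fixed $\delta>0$, it can instead use $\gamma^{-\delta}$ rounds, up to logarithms, and polynomially many users.
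\end{abstract}

\section{Introduction}
Learning a linear classifier is one of the oldest problems in machine learning, and the classical algorithms for it are iterative. In the local model of differential privacy (LDP), each of $n$ users holds one example and sends only randomized messages. Every iteration then costs a round of communication. Given enough rounds, polynomially many users suffice to learn halfspaces over $\{\pm1\}^d$ \cite{BFKV,KLNRS}. If the data have margin $\gamma$, the Perceptron uses $O(1/\gamma^2)$ rounds \cite{DaganF}, and accelerated methods use $\tilde O(1/\gamma)$ iterations \cite{LS}.

Smith, Thakurta and Upadhyay \cite{STU} asked whether this interaction is necessary. A single round is now known to require exponentially many users, both for general halfspaces \cite{DanielyF} and for halfspaces with a margin \cite{DaganF}. Dagan and Feldman \cite{DaganF} left open whether linear classification can be solved in a \emph{small number} of rounds. They noted that no such lower bound was known even without a margin, while all known techniques used polynomially many rounds. Lower bounds for parallel optimization \cite{Nem} and parallel boosting \cite{LS,KL} do not answer the question, because they restrict how the algorithm accesses the data.

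\subsection{Moment matching and global decay}
Two distributions are hard to tell apart if their low-degree moments agree. Musco, Musco, Rosenblatt and Singh \cite{MMRS} gave a sharp form of this principle for Lipschitz test functions on $[-1,1]$. They replace the ``local'' bound $|c_j|=O(1/j)$ on each Chebyshev coefficient of the test function with the ``global'' bound $\sum_j j^2c_j^2=O(1)$, which follows from Parseval's identity. This yields a weighted matching condition, in which the error allowed in a moment grows with its degree.

We prove a bound of similar form for a different family of test functions, the likelihoods of private messages. These are bounded but not smooth, so the decay has to come from a random encoding of the data. We work on $\{\pm1\}^N$, where the multivariate Chebyshev polynomials reduce to the monomials $\chi_S(u)=\prod_{a\in S}u_a$.

\subsection{Our contributions}
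Let $(\xi,u)$ be a random pair, where $\xi$ takes finitely many values and $u\in\{\pm1\}^N$. Fix a width $w\ge2$. A \emph{key} $v$ gives each $a\in[N]$ a position $j_a\in[w]$ and a sign $\sigma_a\in\{\pm1\}$. Encode $u$ as a matrix $X\in\{\pm1\}^{N\times w}$ with $X_{a,j_a}=\sigma_au_a$ and all other entries independent and uniform. Let $P_v$ be the law of $(\xi,X)$.

Partition $[N]$ into \emph{layers} $U_1,\dots,U_{r+1}$, and write $u_{<t}$ for the bits in the layers before $U_t$. Our main tool says when a protocol can uncover only one layer of the key per round.

\begin{theorem}\label{thm:main}
Suppose that for every $t\le r$ and every $S\subseteq U_t\cup\dots\cup U_{r+1}$ with $S\not\subseteq U_t$,
\begin{equation}\label{eq:cond}
\big|\E[\chi_S(u)\mid \xi,u_{<t}]\big|\le \Gamma\cdot w^{|S|/2}.
\end{equation}
Draw $v$ uniformly, and run an $r$-round $\e$-LDP protocol, $\e\le1$, on $n$ samples from $P_v$. The joint law of $v$ and the transcript is within total variation distance $8nr\Gamma$ of a law under which the keys of $U_{r+1}$ are uniform and independent of everything else.

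In particular, we may take $\Gamma=w^{-k/2}$ if the moments in \eqref{eq:cond} vanish whenever $|S|<k$.
\end{theorem}

The theorem allows full interaction, so a user may speak in every round. We use it through the following immediate consequence.

\begin{corollary}\label{cor:main}
Let $\Lambda(v,h)\in[0,1]$ have average at least $1/2$ over the keys of $U_{r+1}$, for every $h$ and every choice of the other keys. Under the assumptions of Theorem~\ref{thm:main}, the output $h$ of the protocol satisfies $\E\Lambda(v,h)\ge 1/2-8nr\Gamma$.
\end{corollary}

The encoding is that of Sherstov's pattern matrices \cite{She}. Our decay bound, Lemma~\ref{lem:decay}, is the computation behind their spectrum, written in the form used in \cite{MMRS}. Dagan and Feldman combined random signs with matched moments for one round, and revealing one secret per round is standard in parallel optimization \cite{Nem}. The main new ingredients are \emph{linearly separable} distributions that satisfy \eqref{eq:cond} over many layers.

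\subsection{Applications}
Throughout, $\e\in(0,1]$, error means expected classification error, and $\gamma$ is sufficiently small in the lower bounds. The lower bounds for margin $\gamma$ hold in every dimension $d\ge1/\gamma$.

\paragraph{Application 1: Learning with Constant Error.}
Our first result answers the question of \cite{DaganF} in the negative. It holds for arbitrary hypotheses, even if they are only slightly better than guessing.

\begin{theorem}\label{thm:weak}
For every $C>0$ there is $c>0$ such that the following hold for large $d$ and small $\gamma$.
\begin{enumerate}
\item[(a)] An $\e$-LDP protocol that learns halfspaces over $\{\pm1\}^d$ to error $0.49$ with at most $d^C$ users has at least $d^{c}$ rounds.
\item[(b)] An $\e$-LDP protocol that learns halfspaces of margin $\gamma$ to error $0.49$ with at most $\gamma^{-C}$ users has at least $c\log(1/\gamma)/(\log\log(1/\gamma))^2$ rounds.
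\end{enumerate}
\end{theorem}

With \cite{BFKV,KLNRS}, part (a) shows that the round complexity of learning halfspaces from polynomially many users is $d^{\Theta(1)}$. To our knowledge, even two rounds had not been ruled out.

\paragraph{Application 2: The Cost of Few Rounds.}
For small error, the exponential lower bound persists for every constant number of rounds.

\begin{theorem}\label{thm:few}
There is an absolute constant $C$ such that, if $k\ge2$ is an integer and $k^{Cr}\le1/\gamma$, every $r$-round $\e$-LDP protocol that learns halfspaces of margin $\gamma$ to error $\gamma$ has at least $\gamma^{-k/10}$ users.
\end{theorem}

Thus polynomially many users need $\Omega(\log(1/\gamma))$ rounds, and quasi-polynomially many need $\Omega(\log(1/\gamma)/\log\log(1/\gamma))$ rounds.

For one round, \cite{DaganF} proves a lower bound of $\exp(\Omega(\gamma^{-s}))$ for every $s<2/5$, which holds even for error close to $1/2$. For error $1/10$ we find the optimal exponent.

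\begin{theorem}\label{thm:one}
To learn halfspaces of margin $\gamma$ to error $1/10$ in one round, $2^{\Omega(1/\sqrt\gamma)}$ users are necessary and $(2d)^{O(1/\sqrt\gamma)}/\e^2$ users are sufficient.
\end{theorem}

\paragraph{Application 3: Proper Learning.}
A learner is \emph{proper} if it outputs a halfspace, as the Perceptron and support vector machines do. Such learners need polynomially many rounds even with a margin.

\begin{theorem}\label{thm:proper}
There is an absolute constant $C$ such that, if $k\ge2$ is an integer and $(rk)^{Ck}\le1/\gamma$, every proper $r$-round $\e$-LDP protocol that learns halfspaces of margin $\gamma$ to error $\gamma$ has at least $\gamma^{-k/10}$ users.
\end{theorem}

\subsection{A protocol with few rounds}
For arbitrary hypotheses, matching noisy moments also gives an algorithm.

\begin{theorem}\label{thm:upper}
Let $\gamma,\alpha\le1/2$, and let $1\le k\le\log_2(1/\gamma)$ be an integer. There is an $\e$-LDP protocol that learns halfspaces of margin $\gamma$ in $\R^d$ to error $\alpha$ with $(d/\gamma)^{O(k)}\alpha^{-O(1)}/\e^2$ users in
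\[
O\big(\gamma^{-4/k}\,k^2\log(1/\gamma)\log(2d)\log(1/\alpha)\big)\quad\text{rounds.}
\]
\end{theorem}

Take $d=\lceil1/\gamma\rceil$, $\alpha=\gamma$ and $k=\lfloor\log_2(1/\gamma)\rfloor$. Theorems~\ref{thm:few} and~\ref{thm:upper} then show that the round complexity with quasi-polynomially many users is $\log^{\Theta(1)}(1/\gamma)$.

We leave a gap in one case. For arbitrary hypotheses, a margin, and polynomially many users, our lower bound is $\Omega(\log(1/\gamma))$ rounds and our upper bound is $\gamma^{-\delta}$ rounds for every fixed $\delta>0$.

\section{Preliminaries}
\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean or spectral norm, and $\preceq$ for the semidefinite order. The \emph{weight} of a polynomial is the sum of the absolute values of its coefficients. Two laws on a cube are \emph{$k$-matched} if they give the same expectation to every $\chi_S$ with $|S|<k$.

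\paragraph{Halfspaces.} A distribution on examples $(x,y)\in\R^d\times\{\pm1\}$ is \emph{separable} if $y\ip{\theta,x}>0$ almost surely for some unit vector $\theta$. It has \emph{margin} $\gamma$ if moreover $\|x\|\le1$ and $y\ip{\theta,x}\ge\gamma$ almost surely. A learner must meet its error bound on every such distribution. A proper learner outputs a vector $\theta$, which errs when $y\ip{\theta,x}\le0$.

In each lower bound, the example is a function of $(\xi,X)$ that does not depend on the key, so Theorem~\ref{thm:main} applies to the learner. A polynomial in $u$ is a polynomial in $X$ with the same coefficients up to sign. We can raise the dimension by padding.

\paragraph{Protocols.} Users hold independent examples. In each round, every user sends a message from a countable set. Its law depends on her example, on all messages of earlier rounds, and on public randomness. The protocol is \emph{$\e$-LDP} if, for each value of the public randomness, changing one example changes the probability of each transcript by a factor of at most $e^\e$.

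A \emph{statistical query} of tolerance $\tau$ asks for $\E\phi(x,y)$ up to error $\tau$, where $|\phi|\le1$. Answering each query by randomized response on fresh users gives the following.

\begin{fact}[\cite{KLNRS}]\label{fact:sq}
An algorithm that makes $Q$ queries of tolerance $\tau$ in $r$ batches can be simulated, with failure probability $\delta$, by an $r$-round $\e$-LDP protocol with $O(Q\log(2Q/\delta)/(\e\tau)^2)$ users.
\end{fact}

\paragraph{Standard Tools.} We use three classical facts.

\begin{fact}[\cite{Hoe}]\label{fact:hoe}
A sum of $m$ signs, drawn independently or without replacement, deviates from its mean by $s$ or more with probability at most $2e^{-s^2/(2m)}$.
\end{fact}

\begin{fact}[\cite{MP}]\label{fact:sym}
The average of $\chi_S$ over the strings with a given coordinate sum is a polynomial of degree at most $|S|$ in that sum.
\end{fact}

\begin{fact}[\cite{NS}]\label{fact:or}
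A polynomial that is within $1/3$ of the indicator of a single point, everywhere on $\{\pm1\}^m$, has degree at least $\sqrt{m/6}$.
\end{fact}

\section{Main Analysis}
The proof of Theorem~\ref{thm:main} rests on the following bound.

\begin{lemma}[Global Coefficient Decay]\label{lem:decay}
Let $\phi:\{\pm1\}^{N\times w}\to[-1,1]$, and expand $\E[\phi(X)\mid u]=\sum_Sc_S(v)\chi_S(u)$. For a uniform key $v$, we have $\E[c_Sc_{S'}]=0$ whenever $S\ne S'$, and
\[
\sum_{S\subseteq[N]} w^{|S|}\,\E[c_S^2]\le1.
\]
\end{lemma}

The local consequence $\E[c_S^2]\le w^{-|S|}$ would not be enough. Summing it over the sets of size $k$ loses a factor $\binom Nk$, whereas Theorem~\ref{thm:weak}(a) uses $w=2$ and $N$ exponential in $k$.

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
Let $P_v^t$ be obtained from $P_v$ by replacing the rows of $X$ in the layers after $U_t$ with fresh uniform bits. This law depends only on the keys of $U_1,\dots,U_t$.

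\emph{One test function.} Fix the keys of the layers before $U_t$, and fix a function $\phi(\xi,X)\in[-1,1]$. We claim that, on average over the remaining keys,
\begin{equation}\label{eq:query}
\E_v\Big|\E_{P_v}\phi-\E_{P_v^t}\phi\Big|\le\Gamma.
\end{equation}
Condition on $\xi$ and on the rows in the layers before $U_t$. Their law is the same under both distributions and does not involve the remaining keys. The conditional moments $m_S$ of the remaining bits of $u$ are those in \eqref{eq:cond}.

Apply Lemma~\ref{lem:decay} to $\phi$ as a function of the remaining rows. Making row $a$ uniform is the same as making $u_a$ uniform. So passing to $P^t_v$ keeps $m_S$ when $S\subseteq U_t$, and sets it to zero otherwise. The difference of the conditional expectations is therefore $\sum_{S\not\subseteq U_t}c_Sm_S$, and
\[
\E_v\Big(\sum_{S\not\subseteq U_t}c_Sm_S\Big)^2=\sum_{S\not\subseteq U_t}m_S^2\,\E[c_S^2]\le\Gamma^2\sum_Sw^{|S|}\E[c_S^2]\le\Gamma^2.
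\]
Taking square roots and averaging over the conditioning gives \eqref{eq:query}.

\emph{One round.} Fix the public randomness, a possible transcript $\pi$ of the first $t-1$ rounds, a user, and a reference input $z_0$. Let $p(\mu)$ be the probability that she next sends $\mu$ if she holds $z_0$. Let $q_\mu(z)$ be the probability that, holding $z$, she sends her messages in $\pi$ followed by $\mu$, when the others speak as in $\pi$.

The probability of a transcript is a product of one such factor per user. Privacy thus implies that $\phi_\mu=q_\mu/q_\mu(z_0)$ takes values in $[1/e,e]$ when $p(\mu)>0$, and that no other $\mu$ is ever sent. The product form also shows that the inputs stay independent given $\pi$. Hence, if the inputs have law $P$, the messages of round $t$ are independent given $\pi$, and our user sends $\mu$ with probability proportional to $p(\mu)\E_P\phi_\mu$. Call the joint law of these messages $K_t(P,\pi)$.

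For nonnegative vectors $a$ and $b$, the total variation distance between their normalizations is at most $\|a-b\|_1/\|a\|_1$. So replacing $P$ with $P'$ changes the law of our user's message by at most
\begin{equation}\label{eq:user}
e\sum_\mu p(\mu)\Big|\E_P\phi_\mu-\E_{P'}\phi_\mu\Big|.
\end{equation}

\emph{All rounds.} The real transcript uses $K_t(P_v,\pi)$ in round $t$. Define an ideal transcript that uses $K_t(P_v^t,\pi)$ instead. Its first $t-1$ rounds depend only on the keys of the layers before $U_t$. Given those keys and rounds, the remaining keys are uniform. By \eqref{eq:query} and \eqref{eq:user}, the two laws for round $t$ differ by at most $ne^2\Gamma$ on average over the ideal process.

Couple the two processes round by round until they first disagree. They disagree with probability at most $e^2nr\Gamma\le8nr\Gamma$. The ideal transcript never uses the keys of $U_{r+1}$.
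\end{proof}

The same argument applies to algorithms that make $n$ statistical queries of tolerance $1/n$ in $r$ batches. Answer batch $t$ according to $P_v^t$. By \eqref{eq:query} and Markov's inequality, all answers are valid except with probability $n^2\Gamma$.

\subsection{Proof of Lemma \ref{lem:decay}}
\begin{proof}
Expand $\phi=\sum_T\hat\phi(T)\chi_T$ over $T\subseteq[N]\times[w]$. Averaging over the uniform entries removes every $T$ that contains one of them, so
\[
c_S(v)=\hat\phi\big(\{(a,j_a):a\in S\}\big)\prod_{a\in S}\sigma_a.
\]
The random signs make distinct coefficients orthogonal. Moreover, $w^{|S|}\E[c_S^2]$ is the sum of $\hat\phi(T)^2$ over the sets $T$ that have one entry in each row of $S$ and no other entries. These families are disjoint for distinct $S$, and $\sum_T\hat\phi(T)^2\le1$ by Parseval's identity.
\end{proof}

\section{Learning with Constant Error}
A parity of $k$ bits is invisible to moments of degree below $k$. Yet it agrees with a polynomial of much lower degree on all but a few atypical strings, a fact used by Daniely \cite{Dan} for agnostic learning. We hide the label in a parity. To make the data exactly separable, we record each atypical outcome in another hidden parity, and continue in this way. Only the last record is public.

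\begin{proof}[Proof of Theorem~\ref{thm:weak}]
\emph{Construction.} Let $\kappa$ and $K$ be odd, and put $k=\kappa K$ and $L=rk+1$. There are $L$ \emph{levels}, each made of two groups of $k$ bits. A level \emph{encodes} $s\in\{-1,0,1\}$ if it is uniform subject to the parities of its two groups having average $s$. It is \emph{atypical} if the sum of one of its groups exceeds $K$ in absolute value.

Since $k$ is odd, negating a group flips its parity and preserves its absolute sum. So the probability $\eta$ of being atypical does not depend on $s$. By Fact~\ref{fact:hoe}, $\eta\le4e^{-K/(2\kappa)}$.

Draw $y$ uniformly and set $s_L=y$. For $i=L,\dots,1$, let level $i$ encode $s_i$. Set $s_{i-1}=y$ if level $i$ is atypical, and $s_{i-1}=0$ otherwise. Put $\xi=(y,s_0)$. For $t\le r$, layer $U_t$ consists of levels $(t-1)k+1,\dots,tk$. Layer $U_{r+1}$ is level $L$.

\emph{Moments.} Let $S$ be as in \eqref{eq:cond} with $|S|<k$, and condition on $y$. The set $S$ misses some level $j$ of $U_t$, and its part $S'$ above level $j$ is nonempty. The symbol $s_{j-1}$ is independent of the levels above $j$, because $\eta$ does not depend on $s_j$. Hence $s_0$ and the levels below $j$ are jointly independent of the levels above $j$. The moment in \eqref{eq:cond} is therefore a multiple of $\E[\chi_{S'}\mid y]$.

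Consider the lowest level that $S'$ meets. Given all higher levels, any $k-1$ of its bits are uniform. So $\E[\chi_{S'}\mid y]=0$, and we may take $\Gamma=w^{-k/2}$.

\emph{Separability.} The parity of a group is a function of its sum. Interpolate this function at the $K+1$ odd integers in $[-K,K]$. By Lagrange's formula, the resulting polynomial in the bits has degree at most $K$ and weight at most
\[
\sum_{j=0}^K\frac{(2k)^K}{2^Kj!\,(K-j)!}=\frac{(2k)^K}{K!}\le M-1,\qquad\text{where } M=(7\kappa)^K.
\]
Let $p_i$ be the average of this polynomial over the two groups of level $i$. Then $p_i=s_i$ whenever level $i$ is typical. Let $p_0=s_0$ and $F=\sum_{i=0}^LM^{L-i}p_i$.

Let $i$ be the least index with $s_i\neq0$. Levels $1,\dots,i$ are then typical, so $p_j=0$ for $j<i$ and $p_i=y$. Therefore
\begin{equation}\label{eq:lex}
yF\ge M^{L-i}-(M-1)\sum_{j>i}M^{L-j}=1.
\end{equation}
As features, take two signs with average $s_0$, together with all monomials of degree at most $K$ in the $kw$ entries of $X$ that belong to a single group. There are $d_0\le3L(e\kappa w)^K$ features, and $F$ is linear in them with weight at most $M^{L+1}$. After normalization, the margin is at least $M^{-L-1}/\sqrt{d_0}$.

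\emph{Error.} Let $\tilde P_v$ be the variant of $P_v$ in which $s_i=0$ for all $i<L$. The two laws are within total variation distance $L\eta$. Flipping one key sign in each group of level $L$ changes $\tilde P_v$ exactly by negating the label. So Corollary~\ref{cor:main} applies to the error under $\tilde P_v$, and the protocol has error at least
\[
\tfrac12-4Le^{-K/(2\kappa)}-8nrw^{-k/2}.
\]
It remains to make the last two terms $o(1)$.

\emph{Part (a).} Fix $\kappa$ with $\kappa>4(C+1)\log_2(6\kappa)$, and let $w=2$. Let $K$ be the largest odd integer with $(6\kappa)^K\le\sqrt d$. Suppose $r\le e^{K/(4\kappa)}$, a quantity that lies between $d^{\Omega(1)}$ and $d^{1/8}$. Then $d_0\le d$ and $Le^{-K/(2\kappa)}=o(1)$. Also $w^{-k/2}=O(d^{-C-1})$, so the last term is $o(1)$.

\emph{Part (b).} Fix $\kappa>4C$, and put $\ell=\ln(1/\gamma)$. Let $K$ be the least odd integer above $4\kappa\ln\ell$, and let $w=\lfloor\gamma^{-1/(2K)}\rfloor$. Suppose $r\le c\ell/\ln^2\ell$ for small $c$. Then $(L+1)\ln M\le\ell/2$ and $d_0\le1/\gamma$, so the margin is at least $\gamma$. Finally, $Le^{-K/(2\kappa)}\le1/\ell$ and $w^{-k/2}=\gamma^{\kappa/4-o(1)}$.
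\end{proof}

\section{The Cost of Few Rounds}
Here we use two $k$-matched laws, one with an atom on the boundary of a halfspace and one supported strictly inside it. Examples drawn from the second law have slack. We spend this slack on cancelling the moments of the next layer.

\subsection{Proof of Theorem \ref{thm:few}}
\begin{proof}
\emph{Construction.} Layers $U_1,\dots,U_r$ have $2k^4$ bits each. Let $H$ denote half the sum of the bits in a layer. We identify a law of $H$ with the corresponding permutation-invariant law on the layer.

Let $J+k$ be binomial with parameters $(2k,1/2)$. Let $A^0$ and $A^1$ be the laws of $H=J^2$ given that $J$ is even or odd, respectively. Such laws on the squares appear in dual polynomials for OR \cite{Spa}. If $q$ has degree below $k$, then
\[
\sum_{j=-k}^k(-1)^j\binom{2k}{k+j}q(j^2)=0,
\]
since this is a finite difference of order $2k$. By Fact~\ref{fact:sym}, $A^0$ and $A^1$ are $k$-matched. Under $A^1$ we have $H\ge1$. Under $A^0$ we have $H\ge0$, with equality with probability $2\binom{2k}k4^{-k}\ge k^{-1/2}$.

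The uniform law $\nu$ gives probability at least $\lambda=c_0/k^2$ to each of $H=0,\dots,k^2$, for an absolute constant $c_0\in(0,1]$. So $\nu=\lambda A^1+(1-\lambda)B$ for some law $B$. Layer $U_{r+1}$ is a single bit. For this layer, let $H$ be the bit itself, let $A^1$ be the point mass at $1$, and define $B$ by the same identity.

Set $D_{r+1}=A^1$. For $t\le r$, define a law on layers $t,\dots,r+1$ by
\[
D_t=\lambda\,A^0\otimes D_{t+1}+(1-\lambda)\,A^1\otimes B\otimes\nu\otimes\dots\otimes\nu.
\]
Draw $z\sim D_1$ and an independent uniform label $y$. Put $u=yz$ and $\xi=y$. The features are the $d_0=(2k^4r+1)w$ entries of $X$.

\emph{Moments.} By downward induction and the identity defining $B$, the law $D_t$ is $k$-matched with $A^1\otimes\nu\otimes\dots\otimes\nu$. Given the layers before $U_t$, the rest of $z$ is distributed as a mixture of $D_t$, $B\otimes\nu\otimes\dots\otimes\nu$ and the uniform law. Each of these gives expectation zero to $\chi_S$ when $|S|<k$ and $S\not\subseteq U_t$. So we may take $\Gamma=w^{-k/2}$.

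\emph{Separability.} The first nonzero value among $H_1(z),\dots,H_{r+1}(z)$ exists and is positive. Let $M=k^4+1$ and $F=\sum_tM^{r+1-t}H_t(u)$. As in \eqref{eq:lex}, $yF\ge1$. The weight of $F$ is at most $M^{r+1}$, so the margin is at least $M^{-r-1}/\sqrt{d_0}$.

\emph{Error.} The event $H_1=\dots=H_r=0$ has probability $\beta\ge(\lambda/\sqrt k)^r$. On this event, the last bit of $u$ equals $y$ and the other bits are independent of $y$. Flipping the last key sign thus changes the conditional law of the example exactly by negating the label. Apply Corollary~\ref{cor:main} to the conditional error. It shows that the error is at least $\beta/4$ unless $n\ge w^{k/2}/(32r)$.

Take $w=\lfloor\gamma^{-1/2}\rfloor$. If $k^{Cr}\le1/\gamma$ with $C$ large, then $d_0\le1/\gamma$, $M^{r+1}\le\gamma^{-1/2}$ and $\beta/4>\gamma$. Also $w\ge\gamma^{-2/5}$ and $32r\le\gamma^{-1/5}$, so $n\ge\gamma^{-(k-1)/5}\ge\gamma^{-k/10}$.
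\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}
\begin{proof}
\emph{Lower bound.} Let $k=\lfloor\gamma^{-1/2}/6\rfloor$, $m=6k^2$ and $o=(-1,\dots,-1)\in\{\pm1\}^m$. Every polynomial $p$ of degree below $k$ satisfies $|p(o)|\le2\max_{z\ne o}|p(z)|$. Otherwise $2p/(3p(o))$ would contradict Fact~\ref{fact:or}.

By duality, there is a signed measure $\mu$ on the points other than $o$, with $\|\mu\|_1\le2$, such that $\int p\,d\mu=p(o)$ for all such $p$. Its total mass is $1$, so $\|\mu_+\|_1\le3/2$. The laws $A^0=(\delta_o+\mu_-)/\|\mu_+\|_1$ and $A^1=\mu_+/\|\mu_+\|_1$ are $k$-matched, with $A^0(o)\ge2/3$ and $A^1(o)=0$.

Draw $y\in\{\pm1\}$ and $b\in\{0,1\}$ uniformly, and then draw $z\sim A^b$. Layer $U_1$ holds $(u',u'')$, which is $(z,o)$ if $y=1$ and $(o,z)$ otherwise. Layer $U_2$ holds the bit $u_*=(-1)^by$. Let $\xi=y$ and $w=2$. Up to sign, each moment in \eqref{eq:cond} is half the difference between corresponding moments of $A^0$ and $A^1$. So we may take $\Gamma=2^{-k/2}$.

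We always have $y(\sum_a u'_a-\sum_a u''_a+u_*)\ge1$. Hence the $4m+2\le1/\gamma$ entries of $X$, once normalized, have margin at least $\gamma$. The event $z=o$ has probability at least $1/3$. On this event, flipping the last key sign negates the label. By Corollary~\ref{cor:main}, error $1/10$ requires $n\ge2^{k/2}/40$.

\emph{Upper bound.} Let $k=\lceil3/\sqrt\gamma\rceil$, and let $T_k$ be the Chebyshev polynomial of degree $k$. Then $T_k(1+\gamma)\ge1+k^2\gamma\ge10$. The nonnegative polynomial $q(t)=T_k(1+\gamma-t)^2/T_k(1+\gamma)^2$ is at least $1$ for $t\le0$ and at most $0.01$ on $[\gamma,1]$.

For a unit vector $\theta$, the function $q(\ip{\theta,yx})$ is a polynomial in $yx$ of degree $2k$ and weight $(2d)^{O(k)}$. Use Fact~\ref{fact:sq}, with failure probability $0.01$, to estimate all moments of degree at most $2k$ to accuracy $(2d)^{-O(k)}$. This determines $\E q(\ip{\theta,yx})$ to within $0.01$ for every unit $\theta$. A minimizer of the estimate has error at most $0.03$.
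\end{proof}

\section{Proper Learning}
For proper learners we can avoid weights that grow geometrically. We hide a chain of rare examples, each of which forces the correlation with one layer's key to carry over to the next layer.

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
\emph{A hidden atom.} Let $m=(20rk)^3$, and let $z^*\in\{\pm1\}^{2m}$ consist of $m$ entries $-1$ followed by $m$ entries $+1$. We construct a $k$-wise uniform law $Q$ on $\{\pm1\}^{2m}$ such that $Q(z^*)\ge(4m)^{-k}$, and every string in its support has absolute sum at most $m/(2r+2)$.

Take a field of characteristic two whose size lies in $[2m,4m)$. Evaluate a uniform polynomial of degree below $k$ at $2m$ distinct points, and keep one bit of each value as a sign. This gives a $k$-wise uniform string with at most $(4m)^k$ equally likely seeds. The zero polynomial gives the all-ones string.

Permute the coordinates at random, and multiply entrywise by $z^*$. By Fact~\ref{fact:hoe}, each seed violates the bound on the sum with probability at most $2\exp(-m/(32(r+1)^2))<(4m)^{-k}$. So some permutation works for all seeds, and it defines $Q$.

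\emph{Construction.} All $r+1$ layers have $m$ bits. Draw $\xi=(i,y)$ uniformly from $\{0,\dots,r\}\times\{\pm1\}$.
\begin{itemize}
\item If $i=0$, layer $U_1$ is \emph{active} and consists of ones, and $z_0=-r$.
\item If $i\ge1$, layers $U_i$ and $U_{i+1}$ are \emph{active} and have joint law $Q$, and $z_0=1$.
\end{itemize}
Inactive layers are independent and uniform. Let $z$ consist of $z_0$ and the entries of $X$, with the inactive rows set to zero. The example is $(yz/\sqrt{3mw},\,y)$.

\emph{Moments.} Let $S$ be as in \eqref{eq:cond} with $|S|<k$. If $S$ meets an inactive layer, its moment is zero. Otherwise $S\subseteq U_i\cup U_{i+1}$ with $i\ge t$. The conditioning then involves no active layer, and the moment is zero because $Q$ is $k$-wise uniform. So we may take $\Gamma=w^{-k/2}$.

\emph{Separability.} The linear function $z_0+\frac{r+1}m\sum_a\sigma_az_{a,j_a}$ equals $1$ when $i=0$, and is at least $1/2$ otherwise. Its coefficient vector has squared norm $1+(r+1)^3/m\le2$. So the margin is at least $1/(5\sqrt{mw})$.

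\emph{Error.} For a vector $\theta$, let $b_t=\sum_{a\in U_t}\sigma_a\theta_{a,j_a}$. Given $i=0$, the law of $\ip{\theta,z}$ is symmetric about $b_1-r\theta_0$. Given $i\ge1$ and that the active bits equal $z^*$, it is symmetric about $\theta_0-b_i+b_{i+1}$. Each of these $r+1$ events has probability at least $\beta=(4m)^{-k}/(r+1)$.

The $r+1$ centers sum to $b_{r+1}$. If $b_{r+1}\le0$, one center is nonpositive, and $\theta$ has error at least $\beta/2$. Negating the key signs of $U_{r+1}$ negates $b_{r+1}$, so Corollary~\ref{cor:main} applies to the indicator of $b_{r+1}\le0$. The error is therefore at least $\beta/8$ unless $n\ge w^{k/2}/(32r)$.

Take $w=\lfloor\gamma^{-1/2}\rfloor$. If $(rk)^{Ck}\le1/\gamma$ with $C$ large, the dimension is at most $1/\gamma$, the margin is at least $\gamma$, and $\beta/8>\gamma$. As before, $n\ge\gamma^{-k/10}$.
\end{proof}

\section{A Protocol with Few Rounds}
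We now prove Theorem~\ref{thm:upper}. By Fact~\ref{fact:sq}, it suffices to use batches of statistical queries. The algorithm removes regions in which one label predominates, until the moments of what remains are nearly dominated by those of the data with flipped labels. A polynomial with small coefficient norm then shows that little can remain.

This polynomial is Newman's \cite{New}, which was applied to halfspaces in \cite{BRS,KS}. Classifying one region at a time follows \cite{BFKV,DGT}, and our matrix potential is in the spirit of fast spectral filtering \cite{DHL}.

\subsection{Moment matrices and filtering}
Let $\rho=\gamma^{1/k}\le1/2$ and $q(t)=\prod_{i=0}^{k-1}(t+\rho^i)/2$. Every $t\in[\gamma,1]$ lies in some interval $[\rho^{i+1},\rho^i]$. Hence
\[
\gamma^k\le q(t)\le1\qquad\text{and}\qquad|q(-t)|\le\frac{1-\rho}{1+\rho}\,q(t)\le e^{-2\rho}q(t).
\]
Let $e_{1},e_{-1}$ be the standard basis of $\R^2$, and let $D=2(d+1)^k$. Define $\psi(x,y)=e_y\otimes((1,x)/\sqrt2)^{\otimes k}\in\R^D$, so that $\|\psi\|\le1$. If $\theta$ is the unknown separator, then
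\[
q(y\ip{\theta,x})=\ip{c,\psi(x,y)},\qquad c=\sum_{b=\pm1}e_b\otimes\bigotimes_{i=0}^{k-1}\frac{(\rho^i,b\theta)}{\sqrt2},\qquad\|c\|^2\le2.
\]
For a region $R\subseteq\R^d$, let $G(R)=\E[1_R(x)\psi(x,y)\psi(x,y)^\top]$. Define $W(R)$ in the same way, with $-y$ in place of $y$. The potential $\Psi(R)=c^\top G(R)c$ satisfies
\begin{equation}\label{eq:pot}
\gamma^{2k}\Pr[x\in R]\le\Psi(R)\le1\qquad\text{and}\qquad c^\top W(R)c\le e^{-4\rho}\Psi(R).
\end{equation}
Put $\lambda=\rho\gamma^{2k}/360$. Call a region \emph{biased} toward $b$ if label $b$ has at least $e^\rho$ times the mass of label $-b$ in it. In the next two lemmas, each batch has $(d/\gamma)^{O(k)}$ queries of tolerance $(d/\gamma)^{-O(k)}$.

\begin{lemma}[One Filtering Step]\label{lem:filter}
Given $R$ and $Y\succeq0$, one batch suffices to remove from $R$ disjoint regions, each biased toward a known label, so that the remainder $R'$ satisfies
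\[
\tr(YG(R'))\le e^{2\rho}\tr\big(Y(W(R')+2\lambda I)\big).
\]
\end{lemma}
\begin{proof}
Assume $\tr Y=1$, and let $S_b(x)=\lambda+\psi(x,b)^\top Y\psi(x,b)\in[\lambda,2]$. Split $R$ into $M=O(\rho^{-2}\log^2(1/\lambda))$ cells, on each of which $S_1$ and $S_{-1}$ vary by a factor of at most $e^\rho$. In each cell, estimate the mass $p_b$ of each label $b$ with tolerance $\tau=\lambda/(24M)$. Remove the cell if $\hat p_b-\tau\ge e^\rho(\hat p_{-b}+\tau)$ for some $b$. Such a cell is biased toward $b$.

A cell $Z$ that is kept has $p_b\le e^\rho p_{-b}+6\tau$ for both $b$. Therefore
\[
\E[1_ZS_y]\le\sum_bp_b\sup_ZS_b\le e^{2\rho}\sum_bp_{-b}\inf_ZS_b+24\tau\le e^{2\rho}\E[1_ZS_{-y}]+24\tau.
\]
Summing over the kept cells gives $\tr(YG(R'))\le e^{2\rho}(\tr(YW(R'))+\lambda)+\lambda$.
\end{proof}

\begin{lemma}[One Phase]\label{lem:phase}
Given $R_0$, let $T=\lceil\rho^{-1}\ln D\rceil$. In $O(T)$ batches we can remove disjoint regions, each biased toward a known label, so that the remainder $R_T$ satisfies $\Psi(R_T)\le e^{-\rho}\Psi(R_0)+45\lambda$.
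\end{lemma}
\begin{proof}
We construct $R_0\supseteq R_1\supseteq\dots\supseteq R_T$. Put $\delta=\lambda/(T+1)$. By estimating entries and adding multiples of $I$, we obtain symmetric matrices $B$ and $G_t$ with
\begin{align*}
W(R_0)+3\lambda I&\preceq B\preceq W(R_0)+5\lambda I,\\
G(R_t)+(T-t)\delta I&\preceq G_t\preceq G(R_t)+(T-t+1)\delta I.
\end{align*}
The matrices $A_t=B^{-1/2}G_tB^{-1/2}$ then satisfy $0\preceq A_{t+1}\preceq A_t$. Obtain $R_{t+1}$ from $R_t$ by Lemma~\ref{lem:filter} with $Y=B^{-1/2}(A_t)^tB^{-1/2}$. This gives
\[
\tr\big((A_t)^tA_{t+1}\big)=\tr(YG_{t+1})\le e^{2\rho}\tr(YB)=e^{2\rho}\tr\big((A_t)^t\big).
\]
If $f$ is a unit eigenvector of $A_{t+1}$ with eigenvalue $a$, then $a^t\le(f^\top A_tf)^t\le f^\top(A_t)^tf$ by Jensen's inequality. Multiply by $a$ and sum over an eigenbasis to get
\[
\tr\big((A_{t+1})^{t+1}\big)\le\tr\big((A_t)^tA_{t+1}\big)\le e^{2\rho}\tr\big((A_t)^t\big).
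\]
Hence $\|A_T\|\le e^{2\rho}D^{1/T}\le e^{3\rho}$, and so $G(R_T)\preceq e^{3\rho}(W(R_0)+5\lambda I)$. Evaluating both sides at $c$ and using \eqref{eq:pot} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
\begin{proof}
\emph{A weak hypothesis.} Start from $R=\R^d$ and run $J=\lceil\rho^{-1}\ln(4\gamma^{-2k})\rceil$ phases. The final region has $\Psi(R)\le e^{-\rho J}+90\lambda/\rho\le\gamma^{2k}/2$. By \eqref{eq:pot}, its probability is at most $1/2$. Let $h$ be zero on this region, and equal to the favored label on each removed region. Then
\[
\E[yh(x)]\ge\tfrac12\tanh(\rho/2)\ge\rho/5.
\]
This takes $O(JT)=O(\rho^{-2}k^2\log(1/\gamma)\log(2d))$ batches.

\emph{Boosting.} We use AdaBoost \cite{FS} with bounded weights. Start from $F=0$, and call $x$ \emph{live} while $|F(x)|<\ln(2/\alpha)$. Let $\omega=e^{-yF(x)}$ on live points and $\omega=0$ elsewhere, and let $Z=\E\omega$. Estimate $Z$ to within $\alpha/8$, and stop if the estimate is at most $3\alpha/8$.

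Otherwise $Z\ge\alpha/4$. The distribution with density $\omega/Z$ still has margin $\gamma$. Since $\omega\le2/\alpha$, a query to it of tolerance $\tau$ can be answered by two queries of tolerance $\Omega(\tau\alpha^2)$. Find a weak hypothesis $h$ for this distribution, and add $\eta h$ to $F$ on the live points, where $\eta=\rho/10$. Then
\[
\E[\omega e^{-\eta yh}]\le Z(1-\eta\rho/5+\eta^2)=(1-\eta^2)Z.
\]
So $Z$ shrinks by a factor $1-\eta^2$, and $\E e^{-yF}$ stays at most $1$. We stop after $O(\rho^{-2}\log(1/\alpha))$ iterations, with $Z\le\alpha/2$.

Output the sign of $F$. Its errors on live points have mass at most $Z\le\alpha/2$. Its other errors have $e^{-yF}\ge2/\alpha$, so their mass is at most $\alpha/2$. Running this algorithm with $\alpha/2$ in place of $\alpha$, and applying Fact~\ref{fact:sq} with failure probability $\alpha/2$, proves the theorem.
\end{proof}

\begin{thebibliography}{99}
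\bibitem{BRS} R. Beigel, N. Reingold, D. Spielman. PP is closed under intersection. \emph{J. Comput. Syst. Sci.}, 1995.
\bibitem{BFKV} A. Blum, A. Frieze, R. Kannan, S. Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. \emph{Algorithmica}, 1998.
\bibitem{DaganF} Y. Dagan, V. Feldman. Interaction is necessary for distributed learning with privacy or communication constraints. \emph{STOC}, 2020. arXiv:1911.04014.
\bibitem{Dan} A. Daniely. Complexity theoretic limitations on learning halfspaces. \emph{STOC}, 2016.
\bibitem{DanielyF} A. Daniely, V. Feldman. Locally private learning without interaction requires separation. \emph{NeurIPS}, 2019.
\bibitem{DGT} I. Diakonikolas, T. Gouleakis, C. Tzamos. Distribution-independent PAC learning of halfspaces with Massart noise. \emph{NeurIPS}, 2019.
\bibitem{DHL} Y. Dong, S. Hopkins, J. Li. Quantum entropy scoring for fast robust mean estimation and improved outlier detection. \emph{NeurIPS}, 2019.
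\bibitem{FS} Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. \emph{J. Comput. Syst. Sci.}, 1997.
\bibitem{Hoe} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 1963.
\bibitem{KL} A. Karbasi, K. G. Larsen. The impossibility of parallelizing boosting. \emph{ALT}, 2024.
\bibitem{KLNRS} S. Kasiviswanathan, H. Lee, K. Nissim, S. Raskhodnikova, A. Smith. What can we learn privately? \emph{SIAM J. Comput.}, 2011.
\bibitem{KS} A. Klivans, R. Servedio. Learning intersections of halfspaces with a margin. \emph{J. Comput. Syst. Sci.}, 2008.
\bibitem{LS} P. Long, R. Servedio. Algorithms and hardness results for parallel large margin learning. \emph{J. Mach. Learn. Res.}, 2013.
\bibitem{MP} M. Minsky, S. Papert. \emph{Perceptrons}. MIT Press, 1969.
\bibitem{MMRS} C. Musco, C. Musco, L. Rosenblatt, A. V. Singh. Sharper bounds for Chebyshev moment matching, with applications. arXiv:2408.12385, 2024.
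\bibitem{Nem} A. Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. Complexity}, 1994.
\bibitem{New} D. J. Newman. Rational approximation to $|x|$. \emph{Michigan Math. J.}, 1964.
\bibitem{NS} N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. \emph{Comput. Complexity}, 1994.
\bibitem{She} A. Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 2011.
\bibitem{STU} A. Smith, A. Thakurta, J. Upadhyay. Is interaction necessary for distributed private learning? \emph{IEEE Symposium on Security and Privacy}, 2017.
\bibitem{Spa} R. \v{S}palek. A dual polynomial for OR. arXiv:0803.4516, 2008.
\end{thebibliography}
\end{document}
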